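# A Ray–Knight theorem for fractional Brownian motion and the exact spatial modulus of its local time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let L be the local time of fractional Brownian motion from ℝ^N to ℝ^d, in the full range N > Hd where it exists, and let α = (N/H − d)/2. We couple L with a fractional Gaussian field G of regularity α so that √L − G/2 is Hölder of an order strictly greater than α wherever L > 0. A second coupling holds at all times simultaneously. We deduce the exact uniform modulus of continuity, the law of the iterated logarithm and the power variation of L in the space variable, with explicit constants.

## 1. Introduction

Let X: ℝ^N → ℝ^d be fractional Brownian motion (fBm) of index H ∈ (0,1). Thus X(0) = 0, and the coordinates are independent centred Gaussian fields with increment variance |s−s′|^{2H}. Assume N > Hd and put

$$q=\frac NH,\qquad \alpha=\frac{q-d}{2},\qquad \kappa=\int_{\mathbb R^N}e^{-|u|^{2H}/2}\,du=\omega_N2^{q/2}\,\Gamma(1+q/2),$$

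where ω_N is the volume of the unit ball. For t ∈ [0,1], let L_t(x) be the jointly continuous local time of X on D_t = [0,t]×[0,1]^{N−1}. Write D = D_1 and L = L_1.

### What was known

For Brownian motion, the theorems of Ray [22] and Knight [14] show that, at suitable stopping times, x ↦ √L(x) is a Brownian motion plus a drift. The exact spatial modulus is due to McKean [18] and Ray [22]. Exact moduli are also known for large classes of Markov processes, through excursion theory and isomorphism theorems: see Barlow [2], Marcus–Rosen [17] and Fitzsimmons–Rosen [9]. These methods need the Markov property.

For fBm, the theory of Berman [4], Pitt [21] and Geman–Horowitz [10] gives spatial Hölder continuity of every order below min(α,1). Xiao [25] obtained sharp conditions in the *time* variable; see also Lee–Xiao [16]. Boufoussi, Dozzi and Guerbaz [5], whose paper is our starting point, treat multifractional Brownian motion. They too have precise logarithmic moduli in time, but only a Hölder bound below the critical exponent in space. The spatial estimates in the recent papers [7, 24] are likewise upper bounds.

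Gaussian spatial fluctuations were known in distribution at a fixed level, through the central limit theorems of Hu–Nualart–Xu [11], Nualart–Xu [12] and Jaramillo–Nourdin–Nualart–Peccati [13]. To my knowledge, neither an exact almost sure spatial modulus nor a pathwise counterpart of the Ray–Knight theorem was known for any H ≠ 1/2.

### New results

Fix a smooth radial function θ: ℝ^d → [0,1] that vanishes near 0 and equals 1 for |ξ| ≥ 1. Let G be the continuous centred Gaussian field with covariance

$$\mathcal K(x-y)=\frac{\kappa}{(2\pi)^d}\int e^{i\xi\cdot(x-y)}\,\theta(\xi)^2|\xi|^{-q}\,d\xi .$$

Let 𝒢_u(x), u ≥ 0, be the continuous centred Gaussian field with covariance (u∧u′)𝒦(x−y). Write Δ_hF(x) = F(x+h) − F(x).

**Theorem 1.** There are ε = ε(N,d,H) > 0 and a coupling of X, G and 𝒢 such that the following holds almost surely. Let ν be a multi-index and k an integer with |ν| < α < |ν|+k. Error terms are uniform for x in bounded sets and |h| ≤ 1.

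(a) $\Delta_h^k\partial^\nu L(x)=\sqrt{L(x)}\;\Delta_h^k\partial^\nu G(x)+O(|h|^{\alpha-|\nu|+\varepsilon}).$

(b) The function √L − G/2 is locally of class C^{α+ε} on {L > 0}.

(c) Uniformly also in t ∈ [0,1],

$$\Delta_h^k\partial^\nu L_t(x)=\Delta_h^k\partial^\nu \mathcal G_u(x)\big|_{u=L_t(x)}+O(|h|^{\alpha-|\nu|+\varepsilon}).$$

The fields G and 𝒢 are not independent of X. For Brownian motion κ = 4, so G/2 is a standard Brownian motion up to a smooth function, and (b) is the familiar local form of the Ray–Knight theorem. Part (c) is in the spirit of the Wiener sheet approximation of Brownian local time in [8].

**Corollary 2.** Suppose that α < 1, or that d = 1 and α is not an integer. Put m = ⌊α⌋ and α₀ = α − m, and define

$$\omega(r)=r^{\alpha_0}\sqrt{2d\log(1/r)},\qquad \varsigma^2=\frac{\kappa}{(2\pi)^d}\int\frac{|e^{i\xi_1}-1|^2}{|\xi|^{d+2\alpha_0}}\,d\xi .$$

Let L_t^{(m)} denote the m-th spatial derivative.

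(i) Almost surely, for every t ∈ [0,1] and every closed cube Q of positive side,

$$\lim_{r\downarrow0}\ \sup_{x,y\in Q,\ 0<|x-y|\le r}\frac{|L_t^{(m)}(y)-L_t^{(m)}(x)|}{\omega(|y-x|)}=\varsigma\max_Q\sqrt{L_t}.$$

(ii) For each x, almost surely, for every t ∈ [0,1],

$$\limsup_{h\to0}\frac{|L_t^{(m)}(x+h)-L_t^{(m)}(x)|}{|h|^{\alpha_0}\sqrt{2\log\log(1/|h|)}}=\varsigma\sqrt{L_t(x)}.$$

(iii) If d = 1 and 𝒩 is standard normal, then almost surely

$$\sum_{i\in\mathbb Z}\big|\Delta_{2^{-n}}L^{(m)}(i2^{-n})\big|^{1/\alpha_0}\longrightarrow E|\varsigma\mathcal N|^{1/\alpha_0}\int L(x)^{1/(2\alpha_0)}dx .$$

In the critical case, where d = 1 and α is an integer, (i) holds with m = α − 1, ω(r) = r log(1/r) and ς² = 2κ/π.

For real fBm (N = d = 1), the exact uniform modulus is therefore determined for every H ∈ (0,1). For H > 1/3,

$$\alpha=\frac{1-H}{2H},\qquad \varsigma^2=\frac{2^{1+1/(2H)}\,\Gamma(1+\frac1{2H})}{\Gamma(1/H)\sin(\pi\alpha)}.$$

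At H = 1/2 this gives ς = 2, the McKean–Ray constant.

**Corollary 3.** For all N > Hd, almost surely the pointwise Hölder exponent of L equals α at every point of {L > 0}.

We treat a constant Hurst index only, and we do not optimize ε.

### Method

We replace the wavelet coefficients of L by Gaussian variables, one level at a time. At each level we condition on a smooth part of X, chosen so that the remainder has a short range of dependence. The coefficients are then almost jointly Gaussian, and the top level is almost uncorrelated with the lower ones. So the top level can be resampled while the lower ones barely move.

Several tools are borrowed. The finite-range splitting is familiar from log-correlated fields. The wavelet whitening follows [3], and the Stein kernel is that of Nourdin–Peccati [20]. Lemma 8 adapts the transport argument of Ledoux–Nourdin–Peccati [15], which goes back to Otto and Villani. Coordinatewise Gaussian couplings for sums are studied by Ruan [23].

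## 2. Preliminaries

We write ‖·‖_p for the norm of L^p(Ω), where p ≥ 2 is an arbitrary integer. Constants C may depend on p. **Positive exponents c never depend on p.** Both may change from line to line. Put ⟨x⟩ = 1+|x|. Let 𝗉_w be the density of N(0,wI_d), and let P_w be convolution with it.

### 2.1 Classical estimates

For Borel B ⊂ D and F ∈ L¹(ℝ^d),

$$\Big\|\int_B|F(X(s))|\,ds\Big\|_p\le C|B|^{2\alpha/q}\|F\|_{L^1}.\tag{1}$$

Indeed, by Pitt's strong local nondeterminism [21], the joint density of X(s_1),…,X(s_p) is at most C∏_i (min_{0≤l<i}|s_i−s_l|)^{−Hd}, where s_0 = 0. Integrate successively, using ∫_B|s−z|^{−Hd}ds ≤ C|B|^{2α/q}.

By [16, Propositions 2.4 and 2.8], there is γ ∈ (0,1], independent of p, such that

$$\|L_t(x)\|_p\le C,\qquad \|L_t(x)-L_{t'}(x')\|_p\le C(|t-t'|+|x-x'|)^\gamma .\tag{2}$$

After decreasing γ, Kolmogorov's theorem and compact support show that (t,x) ↦ L_t(x) is almost surely globally γ-Hölder.

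### 2.2 Wavelets

Take the real tensor-product Meyer basis of L²(ℝ^d) [19]. It consists of scaling functions φ_n = φ(·−n) and wavelets

$$\psi_\lambda(x)=2^{jd/2}\psi^e(2^jx-n),\qquad \lambda=(j,n,e),\quad j\ge0,\ n\in\mathbb Z^d,\ 1\le e<2^d .$$

These are Schwartz functions, and each ψ^e has compact spectrum in {|ξ| > 1}. Expansions of tempered distributions in this basis converge in 𝒮′. Put |λ| = j and x_λ = 2^{−j}n.

Let S^± be the Fourier multipliers with symbols θ(ξ)(κ|ξ|^{−q})^{±1/2}. Define

$$f_\lambda=S^-\psi_\lambda=2^{j(q+d)/2}f^e(2^j\cdot-n),\qquad \tilde f_\lambda=S^+\psi_\lambda=2^{-j\alpha}\tilde f^e(2^j\cdot-n).$$

Here $f^e$ and $\tilde f^e$ are fixed Schwartz functions. The Fourier transform gives

$$\langle \tilde f_\lambda,f_\mu\rangle=\delta_{\lambda\mu},\qquad \tilde f_\lambda=\int_{\mathbb R^N}P_{|u|^{2H}}f_\lambda\,du,\qquad \|P_wf_\lambda\|_\infty\le C2^{j(q+d)/2}e^{-4^jw/2}.\tag{3}$$

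Rapid decay and Cauchy–Schwarz give

$$\sum_{|\mu|\le J}|\nabla f_\mu(x)|^2\le C2^{J(q+d+2)},\qquad \sum_{|\mu|\le J}|\langle\Phi,f_\mu\rangle|^2\le C2^{Jq}\|\Phi\|_{L^2}^2.\tag{4}$$

The coefficients we study are

$$c_\lambda(t)=\langle L_t,f_\lambda\rangle=\int_{D_t}f_\lambda(X(s))\,ds .$$

Expanding S^−L_t in the basis and applying S^+ yields

$$L_t=\sum_\lambda c_\lambda(t)\tilde f_\lambda+\Big[(I-S^+S^-)L_t+\sum_n\langle L_t,S^-\varphi_n\rangle S^+\varphi_n\Big].\tag{5}$$

Since ‖L_t‖_{L¹} ≤ 1, the bracket is smooth, and each of its derivatives is bounded uniformly in t.

### 2.3 A finite-range splitting

Let ρ = χ∗χ, where χ ≥ 0 is a nonzero smooth radial function supported in {|u| ≤ 1/2} ⊂ ℝ^N. By scaling, we can normalize ρ so that

$$2\int_0^\infty(\rho(0)-\rho(u/r))\,r^{2H-1}dr=|u|^{2H}.$$

Fix ℓ ∈ (0,1]. Let Z and V be independent continuous centred Gaussian fields, each with d i.i.d. coordinates, defined as follows.

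- Z is stationary, with covariance R(u) = ∫_0^ℓ ρ(u/r) r^{2H−1}dr.
- V(0) = 0, and V has increment variance 2∫_ℓ^∞ (ρ(0)−ρ(u/r)) r^{2H−1}dr.

Put Y = V − Z(0). Then **X = Y + Z** is an fBm.

We have 0 ≤ R ≤ σ², where σ² := R(0) = ρ(0)ℓ^{2H}/(2H), and R(u) = 0 for |u| ≥ ℓ. Put

$$D_t^\circ=D_t\setminus\{|s|<\ell\},\qquad D^\circ=D_1^\circ .$$

The restriction of Z to D° is independent of Y. We write E_Y for conditional expectation given Y.

The field ∇Y has the law of ℓ^{H−1}A(·/ℓ), where A is a fixed continuous stationary Gaussian field. Borell's inequality and a union bound give

$$P\big(\sup_D|\nabla Y|>z\ell^{H-1}\big)\le C\ell^{-N}e^{-cz^2}.\tag{6}$$

Partition ℝ^N into cubes Q of side ℓ, and keep those meeting D. Suppose that each T_Q is a bounded Hilbert-space-valued function of Y and of Z restricted to {s ∈ D° : dist(s,Q) ≤ ℓ}. Then

$$\Big\|\,\Big|\sum_Q(T_Q-E_YT_Q)\Big|\,\Big\|_p\le C\Big\|\sum_Q|T_Q|^2\Big\|_{p/2}^{1/2}.\tag{7}$$

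To see this, split the cubes into 4^N residue classes. Within each class the T_Q are independent given Y, so symmetrization and the Kahane–Khintchine inequality apply.

For Borel B ⊂ D°, define the Y-measurable functions

$$\Lambda_B(y)=\int_B\mathsf p_{\sigma^2}(y-Y(s))\,ds,\qquad \Lambda_t=\Lambda_{D_t^\circ}.$$

**Lemma 4.** Uniformly in B, t and y,

$$\|\Lambda_B(y)\|_p\le C|B|^{2\alpha/q},\qquad \|L_t(y)-\Lambda_t(y)\|_p\le C\ell^c .$$

*Proof.* We have P_wΛ_B(y) = E_Y∫_B 𝗉_w(y−X(s))ds. Apply (1) and let w → 0 to obtain the first bound. The same identity, with (2) and with (1) on D∖D°, gives

$$\|E_YL_t(y)-\Lambda_t(y)\|_p\le C\ell^{2\alpha N/q}.$$

By (2), L_t(y) is within Cr^γ of P_{r²}L_t(y) in L^p. The latter is within Cr^{−d−1}σ of the Y-measurable variable ∫_{D_t}𝗉_{r²}(y−Y(s))ds. Hence

$$\|L_t(y)-E_YL_t(y)\|_p\le C(r^\gamma+r^{-d-1}\sigma).$$

Take r = σ^{1/(d+2)}. ∎

**Lemma 5.** If |λ| = j, then

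$$\|c_\lambda(t)-c_\lambda(t')\|_p\le C(1+j)^q\big(|t-t'|^{\alpha/q}+2^{-j\alpha}\big).$$

*Proof.* Assume t′ < t. Let B = D_t∖D_{t′} and take ℓ^H = (1+j)2^{−j}. The set B∖D° contributes at most Cℓ^N‖f_λ‖_∞ ≤ C(1+j)^q2^{−jα}. By (3), the conditional mean of the rest is O(2^{−jα}).

Apply (7) with T_Q = ∫_{Q∩B∩D°} f_λ(X(s))ds. We have Σ|T_Q|² ≤ ℓ^N∫_B f_λ(X(s))²ds. By (1), its L^{p/2} norm is at most Cℓ^N2^{jq}|B|^{2α/q} = C(1+j)^q|B|^{2α/q}. ∎

## 3. Conditional Gaussian structure

Fix a level J ≥ 0. In this section and in Proposition 9, take

$$M=2^{\alpha J/(3q+4)},\qquad \ell^H=M2^{-J}.$$

For a = (λ,t) with |λ| ≤ J, put

$$F_a=\int_{D_t^\circ}f_\lambda(X(s))\,ds,\qquad \bar F_a=F_a-E_YF_a .$$

By the volume of the removed ball and by (3),

$$|c_\lambda(t)-F_{\lambda,t}|\le CM^q2^{-J\alpha}\le C2^{-J\alpha/2},\qquad |E_YF_{\lambda,t}|\le Ce^{-cM^2}\ \text{ if }|\lambda|=J.\tag{8}$$

Let Z′ be an independent copy of Z, and let E′ integrate over Z′ only. For b = (μ,t′) define

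$$U_\lambda(s)=\int_0^1E'\,\nabla f_\lambda\big(Y(s)+rZ(s)+\sqrt{1-r^2}\,Z'(s)\big)\,dr,$$

$$\tau_{ab}=\int_{D_t^\circ}\int_{D_{t'}^\circ}R(s-s')\;U_\lambda(s)\cdot\nabla f_\mu(X(s'))\,ds'\,ds .$$

For a centred Gaussian vector Z with covariance matrix R, the standard covariance identity is

$$\mathrm{Cov}(A(Z),B(Z))=\int_0^1E\big\langle\nabla A(rZ+\sqrt{1-r^2}Z'),\,R\,\nabla B(Z)\big\rangle\,dr .$$

Apply it to Riemann sums and pass to the limit by bounded convergence. For any finite family of indices and any smooth function ϕ, we get

$$E_Y[\bar F_a\,\phi(\bar F)]=\sum_bE_Y[\tau_{ab}\,\partial_b\phi(\bar F)].\tag{9}$$

In particular, 𝖢_{ab} := E_Yτ_{ab} is the conditional covariance of F_a and F_b.

**Lemma 6.** For |λ| ≤ J and all t, t′,

$$\Big\|\Big(\sum_{|\mu|\le J}\big|(\tau-\mathsf C)_{(\lambda,t),(\mu,t')}\big|^2\Big)^{1/2}\Big\|_p\le C2^{-\alpha J/2}.$$

*Proof.* Regard (τ_{(λ,t),(μ,t′)})_μ as a square-summable vector. Write it as ΣT_Q by restricting s to Q. These T_Q have the dependence required in (7). By (4),

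$$|T_Q|\le C\sigma^2\ell^N2^{J(q+d+2)/2}\int_{Q\cap D^\circ}|U_\lambda| .$$

Therefore

$$\sum_Q|T_Q|^2\le C\ell^{4H+3N}2^{J(q+d+2)}\int_{D^\circ}|U_\lambda|^2 .$$

On D°, the field Y + rZ + √(1−r²)Z′ has the law of X. Jensen's inequality and (1) give

$$\Big\|\int_{D^\circ}|U_\lambda|^2\Big\|_{p/2}\le C\|\nabla f_\lambda\|_{L^2}^2\le C2^{J(q+2)}.$$

Thus ‖Σ|T_Q|²‖_{p/2} ≤ CM^{4+3q}2^{−2αJ} = C2^{−αJ}. Apply (7). ∎

**Lemma 7.** For |λ| = J and all t, t′,

$$\Big\|\Big(\sum_{|\mu|\le J}\big|\mathsf C_{(\lambda,t),(\mu,t')}-\delta_{\lambda\mu}\Lambda_{t\wedge t'}(x_\lambda)\big|^2\Big)^{1/2}\Big\|_p\le C2^{-cJ}.$$

*Proof.* Write f = f_λ and Λ = Λ_{t∧t′}.

*Step 1: a formula for the covariance.* Put

$$v(u)=2(\sigma^2-R(u)),\qquad w(u)=v(u)-\frac{v(u)^2}{4\sigma^2}.$$

The definition of R gives

$$c\,(|u|\wedge\ell)^{2H}\le v(u)\le|u|^{2H},\qquad |u|^{2H}-v(u)\le C|u|^2\ell^{2H-2}.$$

Also v/2 ≤ w ≤ v, because R ≥ 0.

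Let s and s+u lie in D°. Given Y and X(s) = y, the vector X(s+u) is Gaussian with covariance w(u)I and mean y+ζ, where

$$\zeta=Y(s+u)-Y(s)-\frac{v(u)}{2\sigma^2}\,(y-Y(s)).$$

Hence 𝖢_{(λ,t),(μ,t′)} = ⟨Ψ,f_μ⟩, with

$$\Psi(y)=\int_{D_{t'}^\circ}\mathsf p_{\sigma^2}(y-Y(s))\int_{D_t^\circ-s}P_{w(u)}f(y+\zeta)\,du\,ds-(E_YF_{\lambda,t})\,\Lambda_{t'}(y).$$

Let ⦀·⦀ be the norm of L^p(Ω; L²(ℝ^d)). By (3) and (4), it suffices to prove

$$⦀\Psi-\Lambda(x_\lambda)\tilde f_\lambda⦀\le C2^{-Jq/2-cJ}.\tag{10}$$

Since ‖𝗉_{σ²}‖_{L²} ≤ Cσ^{−d/2} and Λ ≤ Cσ^{−d}, both terms have L² norm at most C2^{CJ} deterministically. In particular, we may assume that J is large.

*Step 2: negligible parts.* Call a term negligible if its ⦀·⦀ norm is O(2^{−AJ}) for every A. Put u_* = (J2^{−J})^{1/H}, which is at most ℓ for large J. The following are negligible:

- the last term of Ψ, by (8);
- the contribution of |u| > u_*, by (3), since 4^Jw(u) ≥ cJ² there;
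- the contribution of |y−Y(s)| > Jσ, by the Gaussian tail of 𝗉_{σ²};
- the contribution of the event {sup_D|∇Y| > Jℓ^{H−1}}, by (6).

*Step 3: the main part.* On what remains,

$$2^J|\zeta|\le CJM\big[u_*/\ell+(u_*/\ell)^{2H}\big],$$

$$4^J\big|w(u)-|u|^{2H}\big|\le CM^2\big[(u_*/\ell)^2+(u_*/\ell)^{4H}\big].$$

Since u_*/ℓ = (J/M)^{1/H} and H < 1, both quantities are O(2^{−cJ}).

Put W(y) = 2^{−Jα}⟨2^J(y−x_λ)⟩^{−d−1}. For 0 ≤ w ≤ J²4^{−J}, |z| ≤ 2^{−J} and i ≤ 2, rapid decay of f^e gives

$$|\nabla^iP_wf(y+z)|\le CJ^{d+1}2^{J(q+i)}W(y).$$

The ball {|u| ≤ u_*} has volume CJ^q2^{−Jq}. By the mean value theorem and the heat equation, replacing P_{w(u)}f(y+ζ) by P_{|u|^{2H}}f(y) therefore changes Ψ(y) by at most C2^{−cJ}W(y)Λ_1(y). After this replacement, we restore the region |y−Y(s)| > Jσ at negligible cost.

Let B be the set of s ∈ D° within distance u_* of ∂D_t°. Then |B| ≤ Cu_*. The inner integral is now always bounded by CJ^CW(y). For s ∉ B it equals

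$$1_{D_t^\circ}(s)\int_{|u|\le u_*}P_{|u|^{2H}}f(y)\,du .$$

By (3), this last integral differs from $\tilde f_\lambda(y)$ by O(e^{−cJ²}), uniformly in y. Also $|\tilde f_\lambda|\le CW$. Up to negligible terms, we obtain

$$|\Psi(y)-\Lambda(x_\lambda)\tilde f_\lambda(y)|\le CW(y)\Big[2^{-cJ}\Lambda_1(y)+J^C\Lambda_B(y)+|\Lambda(y)-\Lambda(x_\lambda)|\Big].$$

By Lemma 4 and (2), the bracket has L^p norm at most C(2^{−cJ} + |y−x_λ|^γ). Finally,

$$\|W\|_{L^2}\le C2^{-Jq/2},\qquad \big\|\,|\cdot-x_\lambda|^\gamma W\big\|_{L^2}\le C2^{-Jq/2-\gamma J}.$$

Minkowski's inequality gives (10). ∎

## 4. Construction of the coupling

The next lemma does not depend on the dimension, and it allows a singular covariance.

**Lemma 8.** Let F be a bounded random vector in ℝ^n and τ a bounded random matrix such that

$$E[F_a\phi(F)]=\sum_bE[\tau_{ab}\partial_b\phi(F)]$$

for all smooth ϕ. Let Σ be a deterministic covariance matrix. Let 𝖠 be a bounded random matrix with the same symmetric part as τ − Σ. For every η > 0 there is a coupling of F with Γ ∼ N(0,Σ) such that, for all a and p,

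$$\|F_a-\Gamma_a\|_p\le\|\mathcal N\|_p\Big(2\eta+\frac1{2\eta}\Big\|\Big(\sum_b\mathsf A_{ab}^2\Big)^{1/2}\Big\|_p\Big).$$

*Proof.* Take Γ ∼ N(0,Σ) and ξ ∼ N(0,I), independent of each other and of (F,τ,𝖠). Put

$$F^s=\sqrt s\,F+\sqrt{1-s}\,\Gamma+\eta\xi,\qquad 0\le s\le1 .$$

For a test function ϕ, the hypothesis and Gaussian integration by parts give

$$\frac d{ds}E\phi(F^s)=\frac12\sum_{a,b}E[(\tau-\Sigma)_{ab}\,\partial_{ab}\phi(F^s)]=\frac1{2\eta}E[\mathsf A\xi\cdot\nabla\phi(F^s)].$$

The second equality uses the symmetry of the Hessian. So the laws of F^s solve the continuity equation with the square-integrable velocity field

$$\mathbf v_s(x)=(2\eta)^{-1}E[\mathsf A\xi\mid F^s=x].$$

The superposition principle [1, Theorem 8.2.1] says that such a weakly continuous solution is the family of marginals of a random absolutely continuous curve 𝐱 satisfying d𝐱/ds = 𝐯_s(𝐱(s)). By Minkowski's and Jensen's inequalities,

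$$\|\mathbf x_a(1)-\mathbf x_a(0)\|_p\le\frac{\|(\mathsf A\xi)_a\|_p}{2\eta}=\frac{\|\mathcal N\|_p}{2\eta}\Big\|\Big(\sum_b\mathsf A_{ab}^2\Big)^{1/2}\Big\|_p .$$

Glue the three couplings (F, F+ηξ), (𝐱(1), 𝐱(0)) and (Γ+ηξ, Γ). ∎

Choose ε₀ > 0 so that Lemmas 6 and 7 hold with the bound C2^{−4ε₀J}. Define the nested time grids

$$\mathbb T_j=2^{-\lfloor4\varepsilon_0j\rfloor}\mathbb Z\cap[0,1].$$

**Proposition 9 (resampling one level).** Fix J and a finite set I of wavelet indices. There exist fBms X, X′ on D, and independent standard Brownian motions (β_λ)_{λ∈I, |λ|=J} that are *independent of X*, with the following property. For λ ∈ I and t ∈ 𝕋_{|λ|},

$$\|c'_\lambda(t)-c_\lambda(t)\|_p\le C2^{-cJ}\qquad(|\lambda|<J),\tag{11}$$

$$\|c'_\lambda(t)-\beta_\lambda(L_t(x_\lambda))\|_p\le C2^{-cJ}\qquad(|\lambda|=J).\tag{12}$$

Moreover, for all t and x,

$$\|L'_t(x)-L_t(x)\|_p\le C2^{-cJ}.\tag{13}$$

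Primes refer to X′. The constants do not depend on I or J.

*Proof.* Use the indices a = (λ,t) with λ ∈ I, |λ| ≤ J and t ∈ 𝕋_{|λ|}. Call a *top* if |λ| = J, and *low* otherwise.

Define a Y-measurable block-diagonal matrix Σ. Its low block is that of 𝖢. Its top block is δ_{λμ}Λ_{t∧t′}(x_λ), which is the conditional covariance of

$$\Gamma^{\rm top}(\beta)=\big(\beta_\lambda(\Lambda_t(x_\lambda))\big)_{\lambda,t}$$

when β is a family of independent Brownian motions, independent of Y.

Let 𝖠′ have zero low rows, entries 2𝖢_{ab} for a top and b low, and entries (𝖢−Σ)_{ab} for a and b both top. Then 𝖠 = τ − 𝖢 + 𝖠′ has the same symmetric part as τ − Σ. By Lemmas 6 and 7, the Euclidean length of every row of 𝖠 has L^p norm at most

$$C|\mathbb T_J|^{1/2}2^{-4\varepsilon_0J}\le C2^{-2\varepsilon_0J}.$$

By (9), Lemma 8 applies conditionally on Y. Take η = 2^{−ε₀J}. The couplings can be chosen measurably in Y by the Jankov–von Neumann selection theorem, because the marginal conditions and the countably many moment bounds are Borel conditions. Sample X from its conditional law given (Y, F̄). We obtain a triple (Y,X,Γ) such that Γ ∼ N(0,Σ) given Y, and

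$$\|\bar F_a-\Gamma_a\|_p\le C2^{-\varepsilon_0J}\quad\text{for all }a.\tag{14}$$

Let 𝗄(· | Y,Γ) be the conditional law of X in this triple.

Now sample Y, and then Γ^{low} from the low block of Σ. Take two independent families of Brownian motions β and β̃, independent of (Y,Γ^{low}). With fresh randomness, sample

$$X\sim\mathsf k\big(\cdot\mid Y,\Gamma^{\rm low},\Gamma^{\rm top}(\tilde\beta)\big),\qquad X'\sim\mathsf k\big(\cdot\mid Y,\Gamma^{\rm low},\Gamma^{\rm top}(\beta)\big).$$

Because Σ is block diagonal, each of X and X′, together with Y and its own Gaussian vector, has the law of the triple above. Also, β is independent of (Y,X).

The two copies share Y and Γ^{low}, so (8) and (14) give (11). Lemma 4 gives (13). Finally, (8) and (14) give (12) with Λ_t in place of L_t. By independence and Lemma 4,

$$\|\beta_\lambda(\Lambda_t(x_\lambda))-\beta_\lambda(L_t(x_\lambda))\|_p=\|\mathcal N\|_p\,\big\|\,|\Lambda_t(x_\lambda)-L_t(x_\lambda)|^{1/2}\big\|_p\le C2^{-cJ}.\qquad∎$$

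We will use a standard consequence of Kolmogorov's theorem and scaling. A Brownian motion β_λ satisfies

$$|\beta_\lambda(u)-\beta_\lambda(u')|\le\Xi_\lambda\,(1+u+u')\,|u-u'|^{1/3}\qquad(u,u'\ge0),\tag{15}$$

where Ξ_λ has all moments and its law does not depend on λ.

**Proposition 10.** There is a coupling of X, a family (β_λ) of independent Brownian motions, and a family (g_λ) of independent standard normal variables, such that for all λ and all t ∈ 𝕋_{|λ|},

$$\|c_\lambda(t)-\beta_\lambda(L_t(x_\lambda))\|_p+\big\|c_\lambda(1)-\sqrt{L(x_\lambda)}\,g_\lambda\big\|_p\le C2^{-c|\lambda|}.\tag{16}$$

*Proof.* First fix a finite set I, and start from any fBm X^{[0]}. At step J, take Brownian motions (β_λ)_{λ∈I, |λ|=J} independent of everything constructed so far. Sample X^{[J+1]} from the conditional law of X′ given (X,β) in Proposition 9, evaluated at X^{[J]} and these Brownian motions.

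With u = L^{[J]}(x_λ), put g_λ = β_λ(u)/√u if u > 0, and g_λ = β_λ(1) otherwise. Given the earlier steps, these variables are independent standard normals. Hence all the g_λ are independent standard normals.

Stop after the highest level of I, and call the last copy X. For |λ| = j, sum (11) and (13) over the later steps and use (12). This gives

$$\|c_\lambda(t)-\beta_\lambda(L^{[j]}_t(x_\lambda))\|_p+\|L_t(x_\lambda)-L_t^{[j]}(x_\lambda)\|_p\le C2^{-cj}.$$

Now (15), the inequality |√u−√u′| ≤ |u−u′|^{1/2}, and Hölder's inequality give (16) for λ ∈ I. The constants do not depend on I. Complete the two families with independent variables for λ ∉ I.

Let I increase to the whole index set. Attach to X the countably many values L_t(x_λ), t dyadic. This augmented X, the family (β_λ) and the family (g_λ) each have a fixed law on a Polish space, so their joint laws are tight. The errors in (16) are continuous functions of these three objects. Any subsequential limit therefore has the required marginals and satisfies (16). ∎

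## 5. Proof of Theorem 1

Use the coupling of Proposition 10. Take further independent standard normals g_n and Brownian motions β_n, n ∈ ℤ^d, and put

$$G=\sum_\lambda g_\lambda\tilde f_\lambda+\sum_ng_nS^+\varphi_n,\qquad \mathcal G_u=\sum_\lambda\beta_\lambda(u)\tilde f_\lambda+\sum_n\beta_n(u)S^+\varphi_n .$$

These are S^+ applied to a white noise and to a cylindrical Brownian motion, so they have the required laws. The sums over n are smooth in x, locally uniformly in u.

**Almost sure bounds.** Suppose that to each λ we attach at most C2^{C|λ|} random variables, and that for every p all their L^p norms are uniformly bounded. Then, almost surely, for every η > 0, they are O(2^{η|λ|}⟨x_λ⟩). Indeed, after division by 2^{η|λ|}⟨x_λ⟩, their p-th moments are summable for large p.

Write j = |λ|, and let t̄ be the last point of 𝕋_j not exceeding t. Apply the preceding observation to:

- the variables g_λ and Ξ_λ;
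- the errors in (16), multiplied by 2^{cj};
- the variables 2^{cj}(c_λ(t) − c_λ(t̄)), for t in a refinement of 𝕋_j of mesh at most 2^{−qj}. Lemma 5 bounds their moments for small c.

The function c_λ is Lipschitz with constant C2^{j(q+d)/2}. It therefore varies by O(2^{−αj}) between points of the refined grid. From now on, constants may be random. For all λ and all t ∈ [0,1], we obtain

$$|c_\lambda(t)-\beta_\lambda(L_{\bar t}(x_\lambda))|+\big|c_\lambda(1)-\sqrt{L(x_\lambda)}\,g_\lambda\big|\le C2^{-cj}\langle x_\lambda\rangle.\tag{17}$$

In particular, c_λ(t), g_λ and β_λ(u) are O(2^{ηj}⟨x_λ⟩) for every η > 0, uniformly in t and in bounded u. By (5), the functions L_t, G and 𝒢_u are locally C^{α′} for every α′ < α. Their series can be differentiated term by term to any order less than α.

**Parts (a) and (c).** Fix t, and fix x in a bounded set. Let r_λ denote either

$$c_\lambda(1)-\sqrt{L(x)}\,g_\lambda\qquad\text{or}\qquad c_\lambda(t)-\beta_\lambda(L_t(x)).$$

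Combine (15) and (17) with the boundedness and joint Hölder continuity of the local time. For every sufficiently small deterministic ε > 0, uniformly in t and x,

$$|r_\lambda|\le C\langle x_\lambda\rangle\,2^{\varepsilon j}\,(2^{-j}+|x-x_\lambda|)^{2\varepsilon}.$$

By rapid decay of $\tilde f^e$, for every multi-index ν′ and |z−x| ≤ k|h|,

$$\sum_{|\lambda|=j}|r_\lambda|\,|\partial^{\nu'}\tilde f_\lambda(z)|\le C2^{j(|\nu'|-\alpha+\varepsilon)}(2^{-j}+|h|)^{2\varepsilon}.\tag{18}$$

Take ε smaller than the distance from α to every integer other than α. With a = α − |ν|, we then have ε < a and a + ε < k.

Up to O(|h|^k) from the smooth terms, the error in (a) or (c) is $\sum_\lambda r_\lambda\Delta_h^k\partial^\nu\tilde f_\lambda(x)$. When 2^j|h| ≤ 1, write Δ_h^k as an integral of k-th derivatives and use (18) with |ν′| = |ν|+k. When 2^j|h| > 1, use (18) with ν′ = ν. The total is at most

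$$C\sum_{2^j|h|\le1}|h|^k2^{j(k-a-\varepsilon)}+C\sum_{2^j|h|>1}2^{-j(a-\varepsilon)}|h|^{2\varepsilon}\le C|h|^{a+\varepsilon}.$$

This proves (a) and (c).

**Part (b).** Put S = √L and k = ⌊α⌋+1. Work near a compact subset of {L > 0}, with h small. There S is C^{α′} for every α′ < α. Hence Δ_h^iS = O(|h|^{min(i,α)−η}) for every η > 0. The discrete Leibniz rule gives, for every η > 0,

$$\Delta_h^kL(x)=\sum_{i=0}^k\binom ki\Delta_h^iS(x)\,\Delta_h^{k-i}S(x+ih)=2S(x)\Delta_h^kS(x)+O\big(|h|^{k-\eta}+|h|^{\alpha+\min(1,\alpha)-\eta}\big).$$

Compare this with (a) for ν = 0, and decrease ε if necessary. We get

$$\Delta_h^k(S-G/2)=O(|h|^{\alpha+\varepsilon}).$$

Since α+ε is not an integer and is less than k, this is the finite-difference characterization of local C^{α+ε} regularity. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 2.** We use the classical Gaussian versions of the statements. Let B be a standard real fBm of index α₀ on ℝ^d. For each cube Q and each point x, the limits in (i) and (ii), with B in place of L_t^{(m)}, equal 1 almost surely [3].

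If d = 1, the dyadic 1/α₀-variation of B on a dyadic interval converges almost surely to E|𝒩|^{1/α₀} times the length of the interval. Indeed, this is the mean of the sums, and their variance decays geometrically.

Adding an independent smooth field to G^{(m)} restores the low frequencies and produces ςB. So these statements hold for G^{(m)}/ς.

In the critical case, G^{(m)} has spectral density κ/(2π|ξ|³) for |ξ| ≥ 1. Its increment variance is asymptotic to (κ/π)h² log(1/|h|). Its exact uniform modulus is √(2κ/π)·r log(1/r), by the critical case of the uniform modulus theorem in [3].

*(i)* Let 𝗆_Q(F) denote the limit in (i) for a function F. Almost surely,

$$\mathsf m_{Q'}(\mathcal G_u^{(m)})=\varsigma\sqrt u$$

for all rational u and all rational cubes Q′. On a large cube Q₀, consider the seminorm

$$[F]=\sup\Big\{\frac{|F(y)-F(x)|}{\omega(|y-x|)}:\ x,y\in Q_0,\ 0<|x-y|\le\tfrac1{10}\Big\}.$$

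By Fernique's theorem, [G^{(m)}] has all moments. Moreover, [𝒢_u^{(m)} − 𝒢_{u′}^{(m)}] has the law of |u−u′|^{1/2}[G^{(m)}]. Kolmogorov's chaining argument shows that u ↦ 𝒢_u^{(m)} is almost surely locally uniformly continuous in this seminorm. It gives this first for dyadic u, and lower semicontinuity of the seminorm extends it to all u.

Suppose that Q′ ⊂ Q₀ is a rational cube and that |L_t − u| ≤ η on Q′, with u rational. Theorem 1(c) gives

$$|\mathsf m_{Q'}(L_t^{(m)})-\varsigma\sqrt u|\le\sup_{|u'-u|\le\eta}[\mathcal G_{u'}^{(m)}-\mathcal G_u^{(m)}].$$

In the noncritical case we use (c) with k = 1. In the critical case, the summation following (18) applies equally with k = a = 1 and gives an error O(|h|). This is still o(ω(|h|)).

The right side tends to 0 with η, uniformly for bounded u. For the upper bound in (i), cover Q by the interiors of finitely many small rational cubes. For the lower bound, take a small rational cube inside Q near a maximizer of L_t.

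*(ii)* Repeat the continuity argument with the seminorm

$$\sup_{0<|h|\le1/10}\frac{|F(x+h)-F(x)|}{|h|^{\alpha_0}\sqrt{2\log\log(1/|h|)}}.$$

It shows that the limsup for 𝒢_u^{(m)} equals ς√u for all u simultaneously. Apply Theorem 1(c).

*(iii)* Only O(2^n) terms are nonzero. The errors in Theorem 1(a) therefore have ℓ^{1/α₀} norm O(2^{−nε}). By Minkowski's inequality, it suffices to find the limit of

$$\sum_iL(i2^{-n})^{1/(2\alpha_0)}\,\big|\Delta_{2^{-n}}G^{(m)}(i2^{-n})\big|^{1/\alpha_0}.$$

Almost surely, the variation measures of G^{(m)} converge vaguely to E|ς𝒩|^{1/α₀}dx. Since L is continuous with compact support, (iii) follows. ∎

For Brownian motion, (iii) recovers the quadratic variation 4∫L(x)dx of Bouleau and Yor [6].

**Proof of Corollary 3.** Section 5 shows that the exponent is at least α. Suppose that L(x) > 0 and that, for some α′ > α, there is a polynomial P of degree less than α′ with

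$$|L(y)-P(y)|\le C|y-x|^{\alpha'}$$

near x. Since L is bounded, such a bound then holds globally. All moments of f_λ vanish, so

$$|c_\lambda(1)|\le C2^{-j(\alpha'-\alpha)}\langle2^j(x_\lambda-x)\rangle^{\alpha'}.$$

Thus c_λ(1) → 0 as j → ∞, uniformly over |x_λ−x| ≤ 2j²2^{−j}. By (17), the same is true of g_λ.

On the other hand, consider runs of j² consecutive indices of level j along the first axis, all with |x_λ| ≤ j. The probability that some run has |g_λ| < 1 throughout is at most

$$C(j2^j)^d\,P(|\mathcal N|<1)^{j^2}.$$

This is summable in j. By the Borel–Cantelli lemma, almost surely no such x exists. ∎
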